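\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title[Radial projections from affine subspaces]{On exceptional sets of radial projections from affine subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\KT}{\operatorname{KT}}
\newcommand{\T}{\mathsf{T}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}{Question}
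\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\begin{abstract}
We find the sharp exceptional set estimate for radial projections with centres of any dimension. Let $K \subset \R^{m+k}$ be a Borel set of dimension $t$ which is not essentially contained in a hyperplane, and let $\pi_W$ be the radial projection from an $(m-1)$-plane $W$. If $\max\{t-m,0\} \le \sigma < \min\{t,k\}$, then
\[ \Hd\{W : \Hd \pi_W(K) \le \sigma\} \le m(k+1) - q(c+1) + \max\{2\sigma - t - k + q + c - 1, 0\}, \]
where $q = \lceil t-\sigma\rceil$ and $c = \lceil k - \sigma\rceil$. Equality is attained for all values of the parameters. We also obtain the sharp estimate for arbitrary Borel sets, and for orthogonal projections of any rank. The latter proves a conjecture of Cholak, Cs\"ornyei, Lutz, Lutz, Mayordomo and Stull.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

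Seen from a typical point, a set in $\R^d$ looks as large as its Hausdorff dimension allows. The same is true if the point is replaced by a typical line or plane. This paper determines how large the family of atypical centres can be.

Write $d = m+k$ with $m,k \ge 1$, and embed $\R^d$ in the real projective space $\PP^d$. A \emph{$j$-plane} is a projective subspace of dimension $j$. Let $\cW$ be the manifold of $(m-1)$-planes, so that $\dim \cW = m(k+1)$. The \emph{radial projection from $W \in \cW$} is the map
\[ \pi_W(y) := \langle W, y\rangle, \qquad y \in \PP^d \setminus W, \]
which sends $y$ to the $m$-plane spanned by $W$ and $y$. Its range is a copy of $\PP^k$. We abbreviate $\pi_W(K) := \pi_W(K \setminus W)$. If $m = 1$, then $W$ is a point $x$, and $\pi_x(y)$ is the direction of $y-x$ up to sign. If $W$ belongs to the $mk$-dimensional manifold $\cW_\infty$ of planes at infinity, then $\pi_W$ is, up to a change of coordinates, an orthogonal projection $\R^d \to \R^k$.

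For a Borel set $K \subset \R^2$ with $\Hd K = t$, Orponen and Shmerkin \cite{OS} proved that
\begin{align}
\label{OS1} \Hd\{x \in \R^2 \setminus K : \Hd \pi_x(K) \le \sigma\} &\le \max\{1+\sigma-t,0\}, && 0 \le \sigma < 1 < t,\\
\label{OS2} \Hd\{x \in \R^2 \setminus K : \Hd \pi_x(K) < t\} &\le 1, && t \le 1.
\end{align}
They did not expect \eqref{OS1} to be sharp, and they asked if \eqref{OS2} improves for sets not concentrated on a line. That question was answered by Orponen, Shmerkin and Wang \cite{OSW}. Versions for point centres in $\R^d$ appear in \cite{BG,OSW,Ren,BFR}. Using the Furstenberg set theorem of Ren and Wang \cite{RW}, Cs\"ornyei and Stull \cite{CS} replaced the right hand side of \eqref{OS1} by the optimal $\max\{2\sigma-t,0\}$. Sharp estimates for point centres in $\R^d$ are the subject of the two very recent preprints \cite{A,B}.

For orthogonal projections, the classical results of Kaufman, Mattila, Falconer and Peres--Schlag \cite{Ka,Ma,Fa,PS} show that the exceptional set has codimension at least $\max\{t-\sigma,k-\sigma\}$. Gan \cite{GanBL} improved on this. The sharp bound was found by Ren and Wang \cite{RW} in the plane, and by Cholak, Cs\"ornyei, Lutz, Lutz, Mayordomo and Stull \cite{C} for $k \in \{1,d-1\}$. The authors of \cite{C} conjectured a formula for all $k$. Over prime fields, Gan \cite{GanFp} had reduced the analogous problem to the plane.

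To state the results, assume that
\begin{equation}\label{range} \max\{t-m,0\} \le \sigma < \min\{t,k\}. \end{equation}
This only excludes trivial cases, since always $t - m \le \Hd \pi_W(K) \le \min\{t,k\}$. Put
\begin{equation}\label{params} q := \lceil t-\sigma\rceil, \qquad c := \lceil k-\sigma\rceil, \qquad s_0 := \max\{2\sigma-t-k+q+c-1,0\} \in [0,1). \end{equation}
The planes $U \subset \PP^d$ with $\Hd (K \setminus U) < \Hd K$ are closed under intersection. The smallest of them is the \emph{essential span} $U_K$ of $K$.

\begin{thm}\label{main} Let $K \subset \R^d$ be a Borel set with $\Hd K = t$, and assume \eqref{range}. Then
\begin{equation}\label{mainBound} \Hd\{W \in \cW : \Hd \pi_W(K) \le \sigma < \dim \pi_W(U_K)\} \le m(k+1) - q(c+1) + s_0. \end{equation}
The condition $\sigma < \dim \pi_W(U_K)$ holds for every $W$ if $\Hd(K \setminus H) = t$ for all hyperplanes $H$, and also if $t > m + \lfloor \sigma \rfloor$.
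\end{thm}

The centres left out of \eqref{mainBound} form a Schubert variety. Adding them back gives the general form of \eqref{OS2}.

\begin{cor}\label{main2} Let $K \subset \R^d$ be a Borel set with $\Hd K = t \le m + \lfloor\sigma\rfloor$, and assume \eqref{range}. Then
\[ \Hd\{W \in \cW : \Hd \pi_W(K) \le \sigma\} \le m(k+1) - \min\big\{q(c+1) - s_0,\ (\lceil t\rceil - \lfloor \sigma\rfloor)c\big\}. \]
\end{cor}

Part of the proof of Theorem \ref{main} also settles the orthogonal problem.

\begin{thm}\label{main3} Let $K \subset \R^d$ be a Borel set with $\Hd K = t$, and assume \eqref{range}. Then
\[ \Hd\{W \in \cW_\infty : \Hd \pi_W(K) \le \sigma\} \le mk - qc + s_0. \]
\end{thm}

The set $K$ enters the proofs only through Frostman's lemma, so it may equally be analytic. Letting $\sigma$ increase to a given threshold in Theorem \ref{main3}, one obtains \cite[Conjecture 1.5]{C}.

\begin{thm}\label{sharp} For all $m,k,t,\sigma$ allowed in their statements, each of the bounds in Theorem \ref{main}, Corollary \ref{main2} and Theorem \ref{main3} is attained by a compact set $K$. In Theorem \ref{main} one may take $U_K = \PP^d$.
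\end{thm}

For $m = 1$, the bound \eqref{mainBound} reads $\max\{\lfloor\sigma\rfloor, 2\sigma-t\}$, which contains the sharp form of \eqref{OS1}. In view of \cite{CS,A,B} we claim no novelty in this case, although the proof below covers it. To our knowledge, Theorem \ref{main} and Corollary \ref{main2} are new for every $m \ge 2$ and $k \geq 1$, and Theorem \ref{main3} is new for $2 \le k \le d-2$. For example, for projections from lines in $\R^3$, the bound \eqref{mainBound} is $2 + \max\{2\sigma-t,0\}$ if $\sigma \ge t-1$. It drops to $\max\{2\sigma-t+1,0\}$ if $\sigma < t-1$.

The only deep input is the planar theorem of Ren and Wang. Projecting and slicing, in the spirit of \cite{C,GanFp}, we deduce from it that a generic $(k-c+1)\times(m-q+1)$ block of the slope of the plane $\pi_W(y)$ has an entropy deficit. The main task is to amplify this deficit, which is smaller than $1$, to nearly $qc$. We do so by passing to a scale where the block satisfies a Katz--Tao condition. Unlike the Frostman condition, this one is inherited by fibres, so a Fourier estimate can be applied alternately to rows and columns. The resulting Proposition \ref{shadow} is a relative of the theorems of Zahl \cite{Za} and Gan \cite{GanU} on unions of lines and planes, and it suffices for Theorem \ref{main3}. For Theorem \ref{main}, we find a further deficit of $q$ in the position of $W$ inside $\pi_W(y)$. This uses incidences between $W$ and $\pi_W(y)$. The idea of exploiting incidences on both sides comes from \cite{Liu,OS,OSW}, and appears in information theoretic form in \cite{CS}.

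\subsection{Positive measure?} The arguments below lose factors $\delta^{-o(1)}$, so they say nothing about the following endpoint.
\begin{question} Let $t > k$. Do the bounds above, in the limit $\sigma \nearrow k$, also hold for the set of $W$ with $\mathcal{H}^k(\pi_W(K)) = 0$? \end{question}
The answer is positive for orthogonal projections \cite{Fa} and for $m=1$ \cite{Or18}.

\subsection{Paper outline} Section \ref{s:red} reduces the upper bounds to the $\delta$-discretised Theorem \ref{disc}. Sections \ref{s:generic} and \ref{s:inc} prepare for its proof, which is given in Section \ref{s:proof}. The examples are in Section \ref{s:ex}.

\subsection{Notation} We write $E(\rho)$ for the closed $\rho$-neighbourhood of $E$. Distances in $\PP^d$, and between planes, are the usual ones between linear subspaces of $\R^{d+1}$. A probability measure $\mu$ is \emph{$t$-Frostman} if $\mu(B(x,r)) \lesssim r^t$. The notation $a \lessapprox b$ means $a \le \delta^{-o(1)}b$ as $\delta \to 0$. Vectors are columns, and $\T$ denotes transposition.

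\section{Reduction to a $\delta$-discretised statement}\label{s:red}

\subsection{Entropy exponents} The following language lets us do all the pigeonholing once and for all. It plays the same role as uniform sets in \cite{OS}, or Kolmogorov complexity in \cite{CS}.

The scale $\delta$ runs through a sequence tending to $0$, and all random variables depend on $\delta$. A \emph{discrete} variable takes $\delta^{-O(1)}$ values. A \emph{geometric} variable takes values in a fixed compact submanifold of a Euclidean space, or in a Euclidean ball of radius $\lessapprox 1$. If $X$ is geometric and $r \in [0,1]$, then $X_r$ is the dyadic cube of side in $(\delta^r/2,\delta^r]$ containing $X$. Where a discrete variable is expected, $X$ stands for $X_1$.

\begin{definition} A \emph{refinement} consists of passing to a subsequence of scales and conditioning on events of probability $\gtrapprox 1$. A discrete variable $Y$ is \emph{flat}, with \emph{exponent} $h(Y)$, if it takes $\lessapprox \delta^{-h(Y)}$ values, each with probability $\lessapprox \delta^{h(Y)}$.
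\end{definition}

A flat variable remains flat under refinement, with the same exponent. By dyadic pigeonholing, any discrete variable can be made flat by a refinement, and by diagonalisation so can countably many. Flatness of tuples involving $X_r$ for rational $r$ implies flatness for all $r$. \emph{Whenever variables are introduced, we refine until all their tuples are flat.} This never changes exponents computed earlier. Set
\[ h(X \mid Y) := h(X,Y) - h(Y), \qquad I(X;X' \mid Y) := h(X \mid Y) - h(X \mid X',Y). \]
The following facts will be used freely.

\begin{enumerate}[(E1)]
\item The exponent is the limit of Shannon entropy divided by $\log(1/\delta)$. So the chain rule holds, and conditioning decreases $h$. If $X$ lives in an $N$-dimensional space, then $r \mapsto h(X_r \mid Y)$ is non-decreasing, $N$-Lipschitz, and vanishes at $0$. For fixed $\epsilon > 0$, with probability $1-o(1)$, the conditional probability of the observed value of $X$ given that of $Y$ lies between $\delta^{h(X \mid Y) + \epsilon}$ and $\delta^{h(X \mid Y) - \epsilon}$.

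\item We say that $Y$ \emph{determines} $X$ if each value of $Y$ is compatible with $\lessapprox 1$ values of $X$. Then $h(X \mid Y) = 0$. In particular, perturbations of size $\lessapprox \delta$ are harmless. So are changes of coordinates with distortion $\lessapprox 1$, which may depend on the conditioning variable. If $I(X;Y' \mid Y) = 0$, then further conditioning on $Y'$ does not affect the exponents, given $Y$, of variables determined by $(X,Y)$.

\item If $\Pr(X = x \mid Y) \lessapprox \delta^{\alpha}$ for all $x$ before a refinement, then $h(X \mid Y) \ge \alpha$ after it. If $X,X'$ are conditionally independent given $Y$ before it, then $I(X;X' \mid Y) = 0$ after it. Indeed, the new law $\Pr'$ has relative entropy $o(\log(1/\delta))$ with respect to $\Pr$. By the chain rule for relative entropy, the $\Pr'$-expectation of $\log[\Pr'(X \mid Y)/\Pr(X \mid Y)]$ is then $o(\log(1/\delta))$ for any $X,Y$. Both claims follow.

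\item \emph{Copies over $Y$} are obtained by sampling the whole configuration several times, independently given $Y$. Each copy has the same exponents as the original, and the copies have zero mutual information given $Y$ by (E3). Geometric variables included in $Y$ agree up to $O(\delta)$ in all copies, and we identify them.

\item Any statement may be applied at scale $\delta^\rho$, $\rho \in (0,1]$, which divides exponents by $\rho$. If $|X - X^0| \lessapprox \delta^r$, where $X^0$ is a function of $Y$ and $r<1$, then $\hat X = \delta^{-r}(X - X^0)$ satisfies $h(\hat X_\rho \mid Y) = h(X_{r+\rho} \mid Y)$. Passing to $\hat X$ and to the scale $\delta^{1-r}$ is called \emph{zooming in}.
\end{enumerate}

A variable $\omega$ in a manifold $\Omega$ is \emph{generic given $Y$} if $h(\omega \mid Y) = \dim \Omega$. Then $I(\omega;Y) = 0$, and $\omega$ is also generic at every scale $\delta^\rho$. If $\omega \mapsto \omega'$ is a smooth fibre bundle, then by the chain rule $\omega$ is generic given $Y$ if and only if $\omega'$ is generic given $Y$ and $\omega$ is generic in its fibre given $(\omega',Y)$.

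\begin{definition} A random point or plane $X$ \emph{avoids $j$-planes given $Y$} if for every $r \in (0,1]$ there is $\eta > 0$ with the following property. For all small $\delta$, and every $j$-plane $H$ which is a function of $Y$, we have $\Pr(X \subset H(\delta^r)) \le \delta^\eta$.
\end{definition}

This property survives refinement, coarsening $Y$, decreasing $j$, and replacing $\delta$ by $\delta^\rho$.

\begin{lemma}\label{copies} Let $a \in \R^n$ be a geometric variable. If $h(a_r \mid Y) \ge \alpha r$ for all $r$, where $\alpha > j$, then $a$ avoids $j$-planes given $Y$. If $a$ avoids $j$-planes given $Y$, then after a refinement $j+2$ copies of $a$ over $Y$ span a simplex of $(j+1)$-volume $\gtrapprox 1$.
\end{lemma}
\begin{proof} The event $a \in H(\delta^r)$ involves $\lessapprox \delta^{-h(Y)-jr}$ values of $(a_r,Y)$, each of probability $\lessapprox \delta^{h(Y) + \alpha r}$. This proves the first claim. For the second, fix $r>0$. With probability $1-o(1)$, each copy is at distance at least $\delta^r$ from the span of the previous ones. Let $r \to 0$ slowly.
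\end{proof}

\subsection{The reduction} Here is the discretised version of Theorems \ref{main} and \ref{main3}. Inequalities involving $r$ are meant for all $r \in [0,1]$ unless stated otherwise.

\begin{thm}\label{disc} Let $1 \le q \le m$ and $0 \le l < k$ be integers, and let $c = k-l$, $s \in (0,1]$ and $\tau \in (0,2]$. Let $y \in \R^d$ and $W \in \cW$ be geometric variables with $\dist(y,W) \gtrapprox 1$, let $L = \pi_W(y)$, and let $Z$ be discrete. Assume that
\[ I(y;W \mid Z) = 0, \qquad h(y_r \mid Z) \ge (q-1+l+\tau)r, \]
and that one of the following holds:
\begin{itemize}
\item[(O)] $W \in \cW_\infty$ and $h(W_r \mid Z) \ge (mk - qc + s)r$;
\item[(R)] $h(W_r \mid Z) \ge (m(k+1) - q(c+1) + s)r$, and $L$ avoids $(m+l)$-planes given $(W,Z)$.
\end{itemize}
Then $h(L \mid W,Z) \ge l + \min\{\tau,(s+\tau)/2,1\}$.
\end{thm}

The next proposition supplies the avoidance in (R). Its proof is modelled on a planar argument of Orponen \cite{Or19}.

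\begin{proposition}\label{noncon} Let $q,l,c,s$ be as in Theorem \ref{disc}. Let $\mu$ be a compactly supported $t$-Frostman measure on $\R^d$ with $t > q+l-1$, and let $\nu$ be an $(m(k+1)-q(c+1)+s)$-Frostman measure on $\cW$. Assume that for $\nu$ almost every $W$, no $(m+l)$-plane containing $W$ has full $\mu$ measure. Then there are $\eta > 0$ and a Borel set $\Gamma \subset \R^d \times \cW$ with $(\mu\times\nu)(\Gamma) > 0$, on which $\dist(y,W) \gtrsim 1$, such that the sections $\Gamma^W$ satisfy
\begin{equation}\label{decay} \mu(\Gamma^W \cap H(\rho)) \lesssim \rho^\eta \end{equation}
for all $W$, all $(m+l)$-planes $H \supset W$, and all $\rho > 0$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main3}, assuming Theorem \ref{disc} and Proposition \ref{noncon}]
Let $l = \lfloor\sigma\rfloor = k-c$. Since $\dim\pi_W(U) = \dim\langle W,U\rangle - m$, the condition $\sigma < \dim \pi_W(U_K)$ says that $W$ and $U_K$ lie in no common $(m+l)$-plane. This is automatic if $\dim U_K > m+l$, which gives the last sentence of Theorem \ref{main}.

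Suppose that \eqref{mainBound} fails. Then it also fails with $s_0$ replaced by some $s \in (s_0,1)$. The number $\tau_0 = t-q+1-l$ satisfies $\sigma - l < \tau_0 < 2$, and $s_0 \ge 2(\sigma-l)-\tau_0$. So we may fix $\tau \in (0,\tau_0)$ and $\sigma'$ with
\begin{equation}\label{sigmaPrime} \sigma < \sigma' < l + \min\{\tau,(s+\tau)/2,1\}. \end{equation}
Put $t' = q-1+l+\tau < t$. Among the $t'$-Frostman measures with compact support in $K$, choose $\mu$ so that the span $U$ of $\spt\mu$ has maximal dimension. Then $\Hd(K \setminus U) \le t'$, since otherwise we could average $\mu$ with a measure on $K \setminus U$. Hence $U \supset U_K$.

The set of $W$ with $\Hd \pi_W(\spt\mu) \le \sigma < \dim\pi_W(U_K)$ is Borel, and contains the set in \eqref{mainBound}. It therefore supports a measure $\nu$ such that $\mu,\nu$ satisfy the hypotheses of Proposition \ref{noncon}. Let $\Gamma$ be the resulting set.

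For $W \in \spt \nu$, the measure $\lambda_W = \pi_W(\mu|_{\Gamma^W})$ is carried by a set of dimension less than $\sigma'$. So almost every $(y,W) \in \Gamma$ satisfies
\begin{equation}\label{heavyBall} \lambda_W(B(\pi_W(y),2^{-n})) \ge 2^{-n\sigma'} \end{equation}
for infinitely many $n$. By the Borel--Cantelli lemma, there are infinitely many $n$ for which the set $\Gamma_n \subset \Gamma$ defined by \eqref{heavyBall} has measure at least $n^{-2}$. For these $n$, let $\delta = 2^{-n}$, and sample $(y,W)$ from $\mu\times\nu$ conditioned on $\Gamma_n$.

This is a refinement of $\mu \times \nu$, so the entropy hypotheses of Theorem \ref{disc}(R) hold by (E3), with $Z$ trivial. Let $H$ be an $(m+l)$-plane depending on $W$. If $L \subset H(\delta^r)$, then $y$ is $O(\delta^r)$-close to an $(m+l)$-plane which contains $W$ and depends only on $W$. Thus \eqref{decay} gives the avoidance hypothesis.

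Finally, fix a $\delta$-cube of centres and an element $W^*$ of it. For $(y,W) \in \Gamma_n$ with $W$ in this cube, \eqref{heavyBall} shows that $(\pi_{W^*}\mu)(B(L,C\delta)) \ge \delta^{\sigma'}$. So $L$ is confined to $\lesssim \delta^{-\sigma'}$ cubes, and $h(L \mid W) \le \sigma'$. By \eqref{sigmaPrime}, this contradicts Theorem \ref{disc}.

The proof of Theorem \ref{main3} is the same, with (O) in place of (R) and $\Gamma = \spt\mu \times \spt\nu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main2}] Let $l = \lfloor\sigma\rfloor$, and let $U$ be a $p$-plane with $p > l$. Then $\dim\pi_W(U) \le \sigma$ if and only if $W$ and $U$, as linear subspaces of $\R^{d+1}$, meet in dimension at least $p-l$. This is impossible if $p > m+l$. Otherwise it defines a Schubert variety of codimension $(p-l)c$. Take $U = U_K$, so that $p \ge \lceil t\rceil$, and use Theorem \ref{main}.
\end{proof}

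\subsection{Proof of Proposition \ref{noncon}}
Let $p = q+l$, and fix a small $\epsilon > 0$. Constants $C$ do not depend on $\epsilon$. Call an $(m+l)$-plane $H$ \emph{$\Delta$-heavy} if $\mu(H(\Delta)) \ge \Delta^\epsilon$. Let $\mathcal{B}_\Delta$ be the set of $W$ contained in two $\Delta$-heavy planes at distance at least $\Delta^\epsilon$ from each other. We claim that
\begin{equation}\label{badW} \nu(\mathcal{B}_\Delta) \le \Delta^{s/2} \qquad \text{for small } \Delta. \end{equation}

The $\rho$-neighbourhood of a $(p-1)$-plane has $\mu$ measure $\lesssim \rho^{t-p+1}$. Let $H$ be $\Delta$-heavy, and draw $p+1$ independent points from $\mu$. With probability at least $(\Delta^\epsilon/2)^{p+1}$, they all lie in $H(\Delta)$, each at distance at least $\Delta^{C\epsilon}$ from the span of the previous ones. They then span a $p$-plane contained in $H(\Delta^{1-C\epsilon})$. By Fubini's theorem, \eqref{badW} follows if we show that, for any two $p$-planes $U^1,U^2$, the set
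\[ \mathcal{S} = \{W : \exists\, H^1,H^2 \supset W \text{ at distance} \ge \Delta^\epsilon \text{ with } U^i \subset H^i(\Delta^{1-C\epsilon})\} \]
satisfies $\nu(\mathcal{S}) \le \Delta^{s-C\epsilon}$.

View all planes as linear subspaces of $\R^{d+1}$. Then $(U^i)^\perp$ has dimension $m-q+c$, and $(H^i)^\perp$ is $\Delta^{1-C\epsilon}$-close to a $c$-dimensional subspace $V^i \subset (U^i)^\perp$. Fix orthonormal coordinates on $(U^2)^\perp$. The space $V^2$ is a graph of bounded slope over some $c$ of these coordinates. So it has a well-conditioned basis of unit vectors, each with $c-1$ vanishing coordinates. One of these vectors, say $\xi$, is at distance $\gtrsim \Delta^\epsilon$ from $V^1$.

Now $V^1$ has $c(m-q)$ degrees of freedom, and $\xi$ has $m-q$. Moreover, $W$ is $\Delta^{1-C\epsilon}$-close to an $m$-dimensional subspace of $(V^1+\R\xi)^\perp$, and such subspaces have $ml$ degrees of freedom. The total is
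\[ D = (c+1)(m-q) + ml = m(k+1) - q(c+1). \]
Thus $\mathcal{S}$ is covered by $\lesssim \Delta^{-D}$ balls of radius $\Delta^{1-C\epsilon}$. Since $\nu$ is $(D+s)$-Frostman, this proves \eqref{badW}.

Define $\Delta_0 = 1/2$ and $\Delta_{j} = \Delta_{j-1}^{2/\epsilon}$. By \eqref{badW}, almost every $W$ lies in only finitely many sets $\mathcal{B}_{\Delta_j}$. Fix such a $W$. Let $G_j = G_j(W)$ be the union of the sets $H(\Delta_j)$ over all $\Delta_j$-heavy planes $H \supset W$. For large $j$, there is a single $(m+l)$-plane $H_j \supset W$ with $G_j \subset H_j(\Delta_{j-1})$. If $\mu(G_j) \ge \Delta_{j-1}^\epsilon$, then $H_j$ is $\Delta_{j-1}$-heavy, and so $G_j \subset G_{j-1}$. In either case,
\[ \mu(G_j \setminus G_{j-1}) \le \Delta_{j-1}^\epsilon. \]
Consequently, almost every $y$ which lies in infinitely many $G_j$ lies in all but finitely many of them. Such a point belongs to $H_\infty$, a fixed subsequential limit of the planes $H_j$. Note that $W \subset H_\infty$, so $\mu(H_\infty) < 1$ by hypothesis. It follows that for some $j_0$, the set
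\[ \Gamma = \{(y,W) : \dist(y,W) \ge 1/j_0, \text{ and } y \notin G_j(W) \text{ for all } j \ge j_0\} \]
has positive measure. If $H \supset W$ and $H(\Delta_j)$ meets $\Gamma^W$ for some $j \ge j_0$, then $H$ is not $\Delta_j$-heavy. This gives \eqref{decay} with $\eta = \epsilon^2/2$. \qed

\section{Generic projections and submatrices}\label{s:generic}

\begin{definition} Let $X$ be a geometric variable in an $N$-dimensional linear space, which may depend on $Y$. Its \emph{Frostman codimension} and \emph{Katz--Tao codimension} given $Y$ are
\[ \Fr(X \mid Y) := \sup_{0<r\le 1}\Big(N - \frac{h(X_r \mid Y)}{r}\Big), \qquad \KT(X \mid Y) := \inf_{0\le r<1}\Big(N - \frac{h(X_1 \mid X_r,Y)}{1-r}\Big). \]
\end{definition}

Note that $h(X \mid Y) \le N - \KT(X \mid Y)$. Lower bounds for $\KT$ survive further conditioning, whereas upper bounds for $\Fr$ do not.

Let $\{U_\omega\}_{\omega \in \Omega}$ be a smooth family of $n$-dimensional subspaces of $\R^N$, where $\Omega$ is a compact manifold with normalised volume $d\omega$. We say that the family has \emph{order $j \geq 1$} if, for all unit vectors $\xi$ and $\rho \in (0,1]$, the set $\{\omega : \dist(\xi,U_\omega) \le \rho\}$ has measure $\lesssim \rho^j\log(2/\rho)$. We need three examples.
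\begin{enumerate}[(F1)]
\item Rotating a vector and deleting $j$ coordinates has order $j$.
\item Multiplying a matrix by an orthogonal matrix on the left and deleting $j$ rows has order $j$. To see this, apply (F1) to the longest column of $\xi$. The same holds for multiplying on the right and deleting $j$ columns.
\item Multiplying a matrix by orthogonal matrices on both sides and deleting one entry has order $1$. Indeed, for uniformly random unit vectors $v,v'$, the event $|v^\T \xi v'| \le \rho$ has probability $\lesssim \rho\log(2/\rho)$.
\end{enumerate}

In the next two statements, the family has order $j$, $X \in \R^N$ is a geometric variable, and $\omega$ is generic given $(X,Z)$. We write $P$ for the orthogonal projection to $U_\omega$, and $P^\perp = \mathrm{id} - P$. The lemma is a high-low estimate in the tradition of \cite{Fa,GSW}.

\begin{lemma}\label{highlow} Let $G(r) = Nr - h(X_r \mid Z)$ and $F(r) = nr - h((PX)_r \mid \omega,Z)$. Then
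\[ F(1) \le \max\{F(r),\, G(1) - jr\}, \qquad 0 < r < 1. \]
\end{lemma}

\begin{proof} We may assume that $n \geq 1$ and, after refining and translating, that $|X| \le 1$. Fix $\epsilon > 0$. For a value $\zeta$ of $Z$, take the conditional law of $X$, discard the $\delta$-cubes of mass exceeding $\delta^{N-G(1)-\epsilon}$, and average over each remaining cube. This gives a density $f_\zeta$ with
\[ \|f_\zeta\|_1 \le 1, \qquad \|f_\zeta\|_2^2 \lesssim \delta^{-G(1)-\epsilon}. \]
For a value $(o,\zeta)$ of $(\omega_1,Z)$, consider the conditional law of $PX$. Let $E(o,\zeta)$ be the union of the $\delta$-cubes which have mass at least $\delta^{n-F(1)+\epsilon}$, and whose ancestor at scale $\delta^r$ has mass at most $\delta^{nr-F(r)-\epsilon}$. For $\omega \in \Omega$, let $E_{\omega,\zeta}$ consist of the points of $U_\omega$ within distance $C\delta$ of some $E(o,\zeta)$ with $\dist(\omega,o) \le \delta$. Then, for all $x$,
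\begin{equation}\label{sizeE} \mathcal{H}^n(E_{\omega,\zeta}) \lesssim \delta^{F(1)-\epsilon}, \qquad \mathcal{H}^n(E_{\omega,\zeta} \cap B(x,\delta^r)) \lesssim \delta^{nr+F(1)-F(r)-2\epsilon}. \end{equation}

By (E1), three things happen with probability $1-o(1)$: the cube $X_1$ is not discarded, $PX \in E(\omega_1,Z)$, and $\omega_1$ has conditional probability at most $\delta^{\dim\Omega-\epsilon}$ given $(X_1,Z)$. Writing $P_\omega f$ for the density of the push-forward of $f$ to $U_\omega$, we infer that
\begin{equation}\label{lowerE} \delta^\epsilon \lesssim \mathbb{E}\int_\Omega\int_{E_{\omega,Z}} P_\omega f_Z \, d\mathcal{H}^n\,d\omega. \end{equation}

Fix $\chi \in C_c^\infty(\R^N)$ with $|1-\hat\chi(\xi)| \lesssim |\xi|^j$. Split $f_\zeta = f^{\mathrm{lo}} + f^{\mathrm{hi}}$, where $f^{\mathrm{lo}} = f_\zeta * \delta^{-rN}\chi(\delta^{-r}\cdot)$. By the second bound in \eqref{sizeE}, the contribution of $f^{\mathrm{lo}}$ to \eqref{lowerE} is $\lesssim \delta^{F(1)-F(r)-2\epsilon}$.

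The Fourier transform of $P_\omega f^{\mathrm{hi}}$ is the restriction of $\widehat{f^{\mathrm{hi}}}$ to $U_\omega$. Since $f^{\mathrm{hi}}$ has bounded support, $|\widehat{f^{\mathrm{hi}}}|^2$ is dominated by its convolution with a rapidly decaying function. Using the order of the family, we get
\begin{align*}
\int_\Omega \|P_\omega f^{\mathrm{hi}}\|_2^2\,d\omega &\lesssim \int |\widehat{f^{\mathrm{hi}}}(\xi)|^2\int_\Omega (1+\dist(\xi,U_\omega))^{-j-1}\,d\omega\,d\xi\\
&\lesssim \int |\widehat{f_\zeta}(\xi)|^2\min\{1,\delta^r|\xi|\}^{2j}\,\frac{\log(2+|\xi|)}{(1+|\xi|)^{j}}\,d\xi \lesssim \delta^{jr-G(1)-2\epsilon}.
\end{align*}
By Cauchy--Schwarz and the first bound in \eqref{sizeE}, the inequality \eqref{lowerE} now gives
\[ \delta^\epsilon \lesssim \delta^{F(1)-F(r)-2\epsilon} + \delta^{(F(1)+jr-G(1)-3\epsilon)/2}. \]
Let $\delta \to 0$, and then $\epsilon \to 0$.
\end{proof}

Parts (a) and (b) below are forms of the Marstrand--Mattila projection and slicing theorems. Parts (c) and (d) are their Katz--Tao counterparts.

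\begin{proposition}\label{proj} The following hold.
\begin{enumerate}[(a)]
\item $\Fr(PX \mid \omega,Z) \le \max\{\Fr(X \mid Z) - j,0\}$.
\item If $\Fr(X \mid Z) \le j$, then $\Fr(P^\perp X \mid PX,\omega,Z) \le \Fr(X \mid Z)$.
\item $\KT(P^\perp X \mid PX,\omega,Z) \ge \min\{\KT(X \mid Z),j\}$.
\item If $\KT(PX \mid \omega,Z) > 0$, then $\KT(X \mid Z) \ge \KT(PX \mid \omega,Z) + j$.
\end{enumerate}
\end{proposition}

We will also use (a) and (d) with $j=0$ when nothing is deleted. They are then trivial.

\begin{proof} For $0 \le r \le \rho \le 1$, put $F^r(\rho) = n(\rho-r) - h((PX)_\rho \mid X_r,\omega,Z)$. This function is continuous and non-decreasing in $\rho$, and $F^0 = F$. Given $\rho' \in [r,1]$, let $\rho \ge r$ be the least number with $F^r(\rho) = F^r(\rho')$. We claim that
\begin{equation}\label{key} F^r(\rho') \le G(\rho) - G(r) - j(\rho-r). \end{equation}
This is trivial if $\rho = r$. Otherwise, add $X_r$ to $Z$, zoom in, and work at scale $\delta^{\rho-r}$. This reduces matters to $r = 0$ and $\rho = 1$. Now $F(r') < F(1)$ for all $r' < 1$, so Lemma \ref{highlow} gives $F(1) \le G(1) - jr'$. Letting $r' \to 1$ proves \eqref{key}.

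Part (a) is \eqref{key} with $r=0$. Next, let $D(r) = (N-n)r - h((P^\perp X)_r \mid PX,\omega,Z)$. Expanding $h(X_r,PX \mid \omega,Z)$ in two ways, and using \eqref{key}, we get
\[ D(r) + F(1) = G(r) + F^r(1) \le \max_{r \le \rho \le 1}\,[G(\rho) - j(\rho-r)]. \]
If $\theta = \Fr(X \mid Z) \le j$, the right hand side is at most $\theta r$. Since $F(1) \ge 0$, this proves (b). If instead $\theta = \KT(X \mid Z)$, then $G(\rho) \le G(1) - \theta(1-\rho)$, so the right hand side is at most $G(1) - \min\{\theta,j\}(1-r)$. Since $D(1) + F(1) = G(1)$, this proves (c).

For (d), let $\theta = \KT(PX \mid \omega,Z) > 0$. For $r \le \rho < 1$,
\[ F^r(1) - F^r(\rho) = n(1-\rho) - h(PX \mid (PX)_\rho,X_r,\omega,Z) \ge \theta(1-\rho) > 0. \]
So \eqref{key} applies with $\rho = \rho' = 1$. It yields $\theta(1-r) \le F^r(1) \le G(1) - G(r) - j(1-r)$, as required.
\end{proof}

We can now amplify an entropy deficit from a generic block to the whole matrix. If $M$ has $m$ columns and $R \in O(m)$, let $M^R$ consist of the first $m-q+1$ columns of $MR^\T$. We write $P_V$ for the orthogonal projection to $V$.

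\begin{proposition}\label{shadow} Let $M$ be a geometric variable in $\R^{n \times m}$, and let $\theta \in (0,1]$, $1 \le q \le m$ and $1 \le c \le n$.
\begin{enumerate}[(i)]
\item Let $(v,R) \in S^{n-1} \times O(m)$ be generic given $(M,Z)$. If $\KT(M^R \mid R,Z) \ge \theta$, then
\[ h(v^\T M \mid P_{v^\perp}M,v,Z) \le m-q+1-\theta. \]
\item Let $(S,R) \in O(n) \times O(m)$ be generic given $(M,Z)$, and let $M^\flat$ consist of the first $n-c+1$ rows of $SM^R$. If $\KT(M^\flat \mid R,S,Z) \ge \theta$, then
\[ h(M \mid Z) \le nm - qc + 1 - \theta. \]
\end{enumerate}
\end{proposition}

\begin{proof} (i) Proposition \ref{proj}(c), applied to the deletion of one row of $M^R$, gives
\[ \KT(v^\T M^R \mid P_{v^\perp}M^R,v,R,Z) \ge \theta. \]
This remains true if we condition on all of $P_{v^\perp}M$. Now $R$ is generic given $(M,v,Z)$, and $v^\T M^R$ is obtained from the vector $v^\T M$ by rotating and deleting $q-1$ coordinates. Hence Proposition \ref{proj}(d) gives $\KT(v^\T M \mid P_{v^\perp}M,v,Z) \ge \theta+q-1$.

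(ii) Let $v^1,\dots,v^n$ be the rows of $S$, let $V^i$ be the span of the first $i$ of them, and put $M^i = P_{V^i}M$ and $n' = n-c+1$. Proposition \ref{proj}(d), applied to the deletion of $q-1$ columns of $M^{n'}$, gives
\[ h(M^{n'} \mid S,Z) \le n'm - (q-1+\theta). \]
Let $i > n'$, and add $v^{i+1},\dots,v^n$ to $Z$. Then $(v^1,\dots,v^i)$ is a generic frame of $V^i$, jointly with $R$. The matrix $M^\flat$ arises from $(M^i)^R$ by deleting $i-n' \ge 1$ generic rows. By Proposition \ref{proj}(d), $(M^i)^R$ has Katz--Tao codimension at least $1$. So part (i) applies with $\theta = 1$ and $v = v^i$, and it gives $h(M^i \mid M^{i-1},S,Z) \le m-q$. Summing over $i$,
\[ h(M \mid Z) \le n'm - (q-1+\theta) + (c-1)(m-q) = nm-qc+1-\theta. \qedhere \]
\end{proof}

\section{Two incidence estimates}\label{s:inc}

A non-empty family $\mathcal{P}$ of dyadic $\delta$-squares in $[0,1)^2$ is a \emph{$(\delta,s,C)$-set} if every ball of radius $\rho \in [\delta,1]$ meets at most $C\rho^s|\mathcal{P}|$ of them. A \emph{dyadic $\delta$-tube} is a dyadic $\delta$-square in the slope-intercept coordinates for lines. It meets a set if one of its lines does.

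\begin{thm}[Ren--Wang {\cite[Theorem 4.1]{RW}}]\label{RWthm} For $s \in (0,1]$, $\tau \in (0,2]$ and $\epsilon > 0$, there is $\eta > 0$ such that the following holds for small $\delta$. Let $\mathcal{P}$ be a $(\delta,\tau,\delta^{-\eta})$-set of squares. For $p \in \mathcal{P}$, let $\mathcal{T}(p)$ be a $(\delta,s,\delta^{-\eta})$-set of dyadic $\delta$-tubes meeting $p$, with $|\mathcal{T}(p)| \sim M$. Then
\[ \Big|\bigcup_{p \in \mathcal{P}}\mathcal{T}(p)\Big| \gtrsim_\epsilon \delta^{-\min\{\tau,(s+\tau)/2,1\}+\epsilon}M. \]
\end{thm}

\begin{cor}\label{RWcor} Let $s,\tau$ be as above. Let $x \in \R^2$ and $\xi \in \R$ be geometric variables, and let $\ell$ be the line through $x$ with slope $\xi$. If $h(x_r \mid Z) \ge \tau r$ and $h(\xi_r \mid x,Z) \ge sr$, then
\[ I(x;\ell \mid Z) \ge \min\{\tau,(s+\tau)/2,1\}. \]
\end{cor}

\begin{proof} After a refinement and an affine change of coordinates, $x$ and the coordinates of $\ell$ lie in $[0,1)^2$. Let $\beta$ be the reciprocal of a large integer. Let $\mathcal{G}$ be the event on which the conditional probabilities of $x_r$ given $Z$, of $\ell_r$ given $(x,Z)$, and of $\ell_1$ given $Z$ are as in (E1), with error $\beta$, for all $r \in \beta\Z \cap [0,1]$.

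Fix a value $\zeta$ of $Z$ with $\Pr(\mathcal{G} \mid \zeta) \ge 3/4$. Let $\mathcal{P}$ consist of the values $p$ of $x_1$ with $\Pr(\mathcal{G} \mid p,\zeta) \ge 1/2$. Let $\mathcal{T}(p)$ consist of the values of $\ell_1$ on $\mathcal{G} \cap \{x_1 = p, Z = \zeta\}$.

Given $\zeta$, the squares in $\mathcal{P}$ have total probability at least $1/2$, and their individual probabilities agree up to $\delta^{-2\beta}$. For $r \in \beta\Z$, each $\delta^r$-square containing one of them has probability at most $\delta^{\tau r-\beta}$. So $\mathcal{P}$ is a $(\delta,\tau,\delta^{-O(\beta)})$-set. For the same reason, $\mathcal{T}(p)$ is a $(\delta,s,\delta^{-O(\beta)})$-set of cardinality $\delta^{-h(\ell \mid x,Z)+O(\beta)}$. We may equalise these cardinalities by passing to subsets. The union of the families $\mathcal{T}(p)$ has at most $\delta^{-h(\ell \mid Z)-\beta}$ elements. Apply Theorem \ref{RWthm}, and let $\beta \to 0$ and then $\epsilon \to 0$.
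\end{proof}

The second estimate concerns an $m$-plane and a hyperplane inside it. For $m=1$ it is the usual Kaufman-type bound, and for $(n,m) = (1,2)$ it is dual to a hairbrush estimate in the style of Wolff \cite{Wo}.

\begin{proposition}\label{hair} Let $A,B \in \R^{n\times m}$, $a \in \R^n$ and $\phi \in \R^m$ be geometric variables with $B = A + a\phi^\T$. Write $W = (B,\phi)$ and $L = (A,a)$. Assume that
\[ h(a_r \mid W,Z) \ge \sigma r \ \text{ for some } \sigma > n-1, \qquad \text{and} \qquad \Fr(\phi \mid L,Z) < 1. \]
Then $I(W;L \mid Z) \ge n(m-1) + \sigma$.
\end{proposition}

\begin{proof} Apply an independent random rotation to $\R^m$, and add it to $Z$. Split off the last coordinate or column, writing $\phi = (\phi',\phi'')$, $A = (A',A'')$ and $B = (B',B'')$. By Proposition \ref{proj}(a)--(b),
\begin{equation}\label{phiSplit} h(\phi' \mid L,Z) = m-1, \qquad \Fr(\phi'' \mid \phi',L,Z) < 1. \end{equation}
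Let $W'$ be the $(n+1)\times(m-1)$ matrix obtained by appending the row $(\phi')^\T$ to $B'$. We first show that
\begin{equation}\label{Wfull} h(W' \mid Z) = (n+1)(m-1). \end{equation}
The argument is an entropy version of Guth's proof \cite{Gu} of the multilinear Kakeya inequality.

By Lemma \ref{copies}, there are copies $L^i = (A^i,a^i)$, $0 \le i \le n$, over $(W,Z)$ such that the vectors $(a^i,1)$ have determinant $\gtrapprox 1$ in absolute value. Let $\beta$ be the reciprocal of a large integer, let $Y = (Z,a^0_\beta,\dots,a^n_\beta)$, and let $b^i$ be the centre of the cube $a^i_\beta$. Expand
\[ W' = \sum_{i=0}^n (b^i,1)(w^i)^\T, \qquad w^i \in \R^{m-1}. \]
Given $Y$, this is a change of coordinates with distortion $\lessapprox 1$. Moreover, $(w^j)_{j\ne i}$ is equivalent to
\[ \sum_{j\neq i}(b^j - b^i)(w^j)^\T = B' - b^i(\phi')^\T = (A^i)' + (a^i-b^i)(\phi')^\T. \]
Since $|a^i-b^i| \lesssim \delta^\beta$, the triple $(L^i,\phi'_r,Y)$ determines $(w^j_{r+\beta})_{j \ne i}$ for $r \le 1-\beta$. It also determines $W'_r$. Therefore
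\begin{align*}
h(W'_{r+\beta} \mid W'_r,Y) &\ge \sum_{i=0}^n h\big(W'_{r+\beta} \mid (w^j_{r+\beta})_{j\ne i},W'_r,Y\big)\\
&\ge \sum_{i=0}^n h(\phi'_{r+\beta} \mid \phi'_r,L^i,Y).
\end{align*}
Sum over $r = 0,\beta,\dots,1-\beta$, and use \eqref{phiSplit} and $h(Y \mid Z) = O(\beta)$. This gives $h(W' \mid Z) \ge (n+1)(m-1) - O(\beta)$, which proves \eqref{Wfull}. Consequently,
\[ I(W';L \mid Z) = h(W' \mid Z) - h(\phi' \mid L,Z) = n(m-1). \]

Next, put $Z' = (W',Z)$, and let $\tilde W$ be a second copy of $W$ over $(L,Z')$. By \eqref{phiSplit} and Lemma \ref{copies}, we may assume that $|\phi''-\tilde\phi''| \gtrapprox 1$. Since $B''-\tilde B'' = (\phi''-\tilde\phi'')a$, the pair $(W,\tilde W)$ determines $L$. Hence
\[ \sigma \le h(L \mid W,Z') = I(L;\tilde W \mid W,Z') \le I(L,W;\tilde W \mid Z') = I(L;\tilde W \mid Z') = I(L;W \mid Z'). \]
The proposition follows, because $I(W;L \mid Z) = I(W';L \mid Z) + I(W;L \mid Z')$.
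\end{proof}

\section{Proof of Theorem \ref{disc}}\label{s:proof}

We argue by induction on $k$, for all $m$ simultaneously. The inductive hypothesis is used only in Section \ref{ss:int}, and only when $k \geq 2$.

\subsection{Coordinates} After a refinement, $y$ and $W$ lie in balls whose radius is any prescribed quantity $\gtrapprox 1$. By a rigid motion we may therefore assume that $y$ is close to the origin, and that $\langle W,0\rangle$ is close to $\R^m \times \{0\}$. Choose $g$ uniformly in a small neighbourhood of the identity in $O(d)$, and choose $R \in O(m)$ and $S \in O(k)$ uniformly. These three choices are independent of each other and of everything else.

We use coordinates $(u,z) \in \R^m \times \R^k$ in which $y$ is represented by $\operatorname{diag}(R,S)\,gy$. In the corresponding homogeneous coordinates, $y = [u:z:1]$ and
\begin{equation}\label{chart} W = \{[\xi : B\xi : \phi\cdot\xi] : \xi \in \R^m \setminus \{0\}\}, \qquad B \in \R^{k\times m},\ \phi \in \R^m. \end{equation}
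Here $|B| \lesssim 1$ and $|\phi| \lessapprox 1$, and we may arrange that $|\phi||y| \le 1/4$. In case (O), $\phi = 0$. The plane $L$ is the graph of $\xi \mapsto A\xi + a$, where
\begin{equation}\label{Aa} a = \frac{z-Bu}{1-\phi\cdot u}, \qquad A = B - a\phi^\T. \end{equation}
Given $W$, the variables $L$ and $a$ are equivalent. Given $y$, so are $L$ and $A$. Given $(y,L)$, the plane $W$ is equivalent to
\[ \psi := \phi/(1-\phi\cdot u). \]
A bar over a vector in $\R^k$, or over a matrix with $k$ rows, denotes its first $l+1$ rows. Before refining further, we record that
\begin{equation}\label{avoid} \text{in case (R), $\bar a$ avoids hyperplanes of $\R^{l+1}$ given $(W,Z,g,R,S)$.} \end{equation}

To see this, fix $g$ and $R$. The vector $b = S^{-1}a$ does not depend on $S$. It avoids $l$-planes given $(W,Z)$, uniformly in $g,R$. Indeed, if $a$ is close to an $l$-plane, then $L$ is close to the span of that plane and $W$. Let $\beta$ be the probability that $\bar a \in H(\delta^r)$, where the hyperplane $H$ is a function of $(W_1,Z,S)$. Take $l+2$ copies of $b$ over $(W,Z)$, independent of $S$. By Jensen's inequality, with probability at least $\beta^{l+2}$ all the corresponding points $\bar a$ lie in $H(\delta^r)$. They then span a simplex of volume $\lessapprox \delta^r$. On the other hand, outside an event of probability $\delta^\eta$, the copies of $b$ span a simplex of volume at least $\delta^{r/3}$, and the random projection multiplies this volume by at least $\delta^{r/3}$. Thus $\beta^{l+2} \le \delta^\eta$, which proves \eqref{avoid}.

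\emph{From now on, all exponents are conditioned on $Z$ and on the rotations, and we omit these from the notation.} When Proposition \ref{proj} or \ref{shadow} is applied with some of the rotations, the remaining ones are included in its variable $Z$.

Let $m' = m-q+1$, and split $u = (u',u'') \in \R^{m'} \times \R^{q-1}$. Split $\phi$ and $\psi$ in the same way. Define
\[ \sigma_* := \inf_{0<r\le1} h(L_r \mid W,u'')/r. \]
Since $h(L \mid W) \ge \sigma_*$, it suffices to derive a contradiction from the counter assumption $\sigma_* < l + \min\{\tau,(s+\tau)/2,1\}$. If $\sigma_* < l$, replace $(l,s,\tau)$ by $(\lfloor\sigma_*\rfloor,1,1)$. This increases $c$ by at least $1$, and it preserves the hypotheses, \eqref{avoid}, and the counter assumption. So we may assume that
\[ \gamma := \sigma_* - l \quad \text{satisfies} \quad 0 \le \gamma < \min\{\tau,(s+\tau)/2,1\}. \]
Then $2\gamma-\tau < \min\{s,\gamma\}$. Fix $s' > \max\{2\gamma-\tau,0\}$ such that
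\begin{equation}\label{sPrime} s' < \min\{s,\gamma\} \ \text{ if } \gamma > 0, \qquad s' < s/2 \ \text{ if } \gamma = 0. \end{equation}
Let $A^\flat$ consist of the first $m'$ columns of $\bar A$, and put
\begin{equation}\label{defw} w := \bar z - A^\flat u' = \bar A(0,u'') + \bar a \in \R^{l+1}. \end{equation}

\subsection{An entropy deficit for the slope} We claim that
\begin{equation}\label{deficit} \Fr(A^\flat \mid y) > 1-s'. \end{equation}
Suppose not. For the proof of this claim, apply further independent random rotations to $\R^{m'}$ and $\R^{l+1}$, and condition on them too. Let $\xi$ be the bottom right entry of $A^\flat$, and let $A^\circ$ be the list of its other entries. By Proposition \ref{proj}(a)--(b) and (F3),
\begin{equation}\label{xi} A^\circ \text{ is generic given } y, \qquad h(\xi_r \mid y,A^\circ) \ge s'r. \end{equation}
Write $w = (w',w'') \in \R^l \times \R$, and let $u^*$ be the last coordinate of $u'$. The point
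\[ x := (u^*,\, w''+\xi u^*) \in \R^2 \]
lies on the line $\ell$ with slope $\xi$ and intercept $w''$.

By \eqref{defw}, the vector $(u'',w',x) \in \R^{q+l+1}$ is the image of $gy$ under a surjective linear map with singular values $\sim 1$. This map depends only on $A^\circ$ and on the rotations other than $g$. By \eqref{xi}, the rotations and $A^\circ$ are jointly generic given $(y,Z)$. So conditioning on $A^\circ$ and the other rotations does not affect the exponents of $y$, and it leaves $g$ generic given $y$. Thus $(u'',w',x)$ and $(u'',w')$ are equivalent to the projections of $y$ to a generic pair of nested subspaces, of dimensions $q+l+1$ and $q+l-1$.

By Proposition \ref{proj}(a), the first projection has Frostman codimension at most $2-\tau$. Applying parts (a)--(b) to it with $j=2$, we obtain
\begin{equation}\label{xFrost} h(w'_r \mid u'',A^\circ) = lr, \qquad h(x_r \mid u'',w',A^\circ) \ge \tau r. \end{equation}

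Fix $\rho \in (0,1]$, and let $Y = (u'',A^\circ_\rho,w'_\rho)$. The pair $(L_\rho,u'')$ determines $A^\circ_\rho$, $w'_\rho$ and $\ell_\rho$. The pair $(y,A^\circ_\rho)$ determines $w'_\rho$ and $x_\rho$. Since $I(y;W \mid u'') = 0$,
\begin{align*}
h(L_\rho \mid W,u'') &\ge I(y;L_\rho \mid W,u'') = I(y;L_\rho,W \mid u'') \ge I(y;L_\rho \mid u'',A^\circ_\rho)\\
&= h(w'_\rho \mid u'',A^\circ_\rho) + I(y;L_\rho \mid Y) \ge l\rho + I(x_\rho;\ell_\rho \mid Y).
\end{align*}
By \eqref{xi} and \eqref{xFrost}, Corollary \ref{RWcor} applies at scale $\delta^\rho$ with conditioning variable $Y$. So the last term is at least $\rho\min\{\tau,(s'+\tau)/2,1\}$. This minimum exceeds $\gamma$ and does not depend on $\rho$, which contradicts the definition of $\sigma_*$. We have proved \eqref{deficit}.

By \eqref{deficit}, the function $r \mapsto ((l+1)m' - 1 + s')r - h(A^\flat_r \mid y)$ has a positive maximum, attained at some $\rho > 0$. \emph{We now replace $\delta$ by $\delta^\rho$.} The hypotheses of the theorem persist, and so do \eqref{avoid}, the genericity of the rotations, and the bound
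\begin{equation}\label{LFrost} h(L_r \mid W,u'') \ge (l+\gamma)r. \end{equation}
Since $y$ and the rotations are independent of $W$, their finer digits are irrelevant for $A^\flat$ at the new scale. Hence the choice of $\rho$ gives
\begin{equation}\label{KTA} \KT(A^\flat \mid y) \ge 1-s'. \end{equation}
The matrix $S^{-1}AR$ is determined by $(y,W,g)$. So Proposition \ref{shadow}(ii) applies to it, and yields
\begin{equation}\label{hA} h(L \mid y) = h(A \mid y) \le mk - qc + s'. \end{equation}
In case (O), $h(A \mid y) = h(W) \ge mk-qc+s$, and we have a contradiction. For the rest of the proof we assume (R).

\subsection{The case $\gamma > 0$} We will show that
\begin{equation}\label{fibre} h(W \mid y,L) \le m-q. \end{equation}
Together with \eqref{hA}, this gives $h(W) = h(W \mid y) \le m(k+1) - q(c+1) + s'$, contrary to (R).

Suppose that $h(W \mid y,L) > m-q+\epsilon$ for some $\epsilon \in (0,1)$. Let $r_0$ minimise $r \mapsto h(W_r \mid y,L) - (m-q+\epsilon)r$ on $[0,1]$. Then $r_0 < 1$, and
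\[ h(\psi_r \mid y,L,W_{r_0}) \ge (m-q+\epsilon)(r-r_0), \qquad r_0 \le r \le 1. \]
The vector $R^{-1}\psi$ is determined by $(y,W,g)$. Zooming in, and applying Proposition \ref{proj}(a) with the rotation $R$ and $j = q-1$, we get
\begin{equation}\label{psiFrost} h(\psi'_r \mid y,L,W_{r_0}) \ge (m'-1+\epsilon)(r-r_0), \qquad r_0 \le r \le 1. \end{equation}
Similarly, the vector $S^{-1}(A(0,u'')+a)$ does not depend on $S$, and it is equivalent to $L$ given $(W,u'')$. By \eqref{LFrost} and Proposition \ref{proj}(a), with the rotation $S$ and $j = c-1$,
\begin{equation}\label{wFrost} h(w_r \mid W,u'') \ge (l+\gamma)r. \end{equation}

We now slice $W$ at the level $u''$. Define
\[ \phi^\flat := \frac{\phi'}{1-\phi''\cdot u''}, \qquad B^\flat := A^\flat + w(\phi^\flat)^\T. \]
Split the columns of $\bar B$ as $(\bar B',\bar B'')$. By \eqref{Aa} and \eqref{defw}, $B^\flat = \bar B' + \bar B''u''(\phi^\flat)^\T$. So $(B^\flat,\phi^\flat)$ is a function of $(W,u'')$ with Lipschitz constant $\lessapprox 1$. Also $\psi' = \phi^\flat/(1-\phi^\flat\cdot u')$, so $\psi'$ and $\phi^\flat$ are equivalent given $y$.

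Let $Y = (W_{r_0},u'')$. Choose a function $(B^0,\phi^0)$ of $Y$ within distance $\lessapprox \delta^{r_0}$ of $(B^\flat,\phi^\flat)$, and put
\begin{gather*}
\hat B = \delta^{-r_0}(B^\flat - B^0), \qquad \hat\phi = \delta^{-r_0}(\phi^\flat - \phi^0),\\
\hat A = \hat B - w\hat\phi^\T = \delta^{-r_0}\big(A^\flat - B^0 + w(\phi^0)^\T\big).
\end{gather*}
Write $\hat W = (\hat B,\hat\phi)$, $\hat L = (\hat A,w)$ and $\lambda = 1-r_0$. Then $\hat W_\lambda$ is determined by $(W,Y)$, and $\hat L_\lambda$ is determined by $(A^\flat,y,Y)$. By \eqref{psiFrost} and \eqref{wFrost}, Proposition \ref{hair} applies at scale $\delta^\lambda$, with $(l+1,m',l+\gamma,Y)$ in place of $(n,m,\sigma,Z)$. It gives
\[ I(\hat W_\lambda;\hat L_\lambda \mid Y) \ge \lambda\big((l+1)m' - 1 + \gamma\big). \]
On the other hand, $I(W;y \mid Y) = 0$, and $(y,Y)$ determines $A^\flat_{r_0}$. So, by \eqref{KTA},
\begin{align*}
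I(\hat W_\lambda;\hat L_\lambda \mid Y) &\le I(W;A^\flat,y \mid Y) = I(W;A^\flat \mid y,Y)\\
&\le h(A^\flat \mid A^\flat_{r_0},y) \le \lambda\big((l+1)m' - 1 + s'\big).
\end{align*}
Since $s' < \gamma$, this is a contradiction. Thus \eqref{fibre} holds.

\subsection{The case $\gamma = 0$}\label{ss:int} Let $\tilde y$ be a second copy of $y$ over $(W,Z,g,R,S)$, and let $\tilde L = \pi_W(\tilde y)$ have coordinates $(\tilde A,\tilde a)$. Let $C$ and $b$ consist of the first $l+1$ rows of $\tilde A$ and $\tilde a$. By \eqref{avoid} and Lemma \ref{copies}, we may assume that $|\bar a - b| \gtrapprox 1$. We claim that
\begin{equation}\label{vGeneric} v := \frac{\bar a - b}{|\bar a - b|} \in S^l \quad \text{is generic given } (y,W). \end{equation}

This is trivial if $l = 0$, so let $l \ge 1$. By \eqref{LFrost} and Proposition \ref{proj}(a), with the rotation $S$ and $j = c-1$, we have $h(\bar a_r \mid W) = h(b_r \mid W) \ge lr$. Also $I(\bar a;b \mid W) = 0$. Before refinement the two copies were conditionally independent, so \eqref{avoid} shows that $b$ avoids hyperplanes given $(\bar a,W)$. The same is then true of the line through $\bar a$ and $b$.

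Thus case (R) of Theorem \ref{disc} applies in $\R^{l+1}$, with point $b$, centre $\bar a$, and $W$ added to the conditioning. The parameters $(m,k,q,l,s,\tau)$ there are $(1,l,1,l-1,1,1)$, and this case is available by induction because $l < k$. It gives $h(v \mid \bar a,W) \ge l$. Since $I(y;\tilde y \mid W) = 0$, this proves \eqref{vGeneric}.

By \eqref{vGeneric}, the pair $(v,R)$ is generic given $(y,W,Z,g,S)$. So \eqref{KTA} and Proposition \ref{shadow}(i), applied to $M = \bar AR$, give
\begin{equation}\label{row} h(v^\T\bar A \mid P_{v^\perp}\bar A,v,y) \le m-q+s'. \end{equation}
Consider the vector $e := \bar z - Cu - b$, which is determined by $(y,\tilde L)$. From \eqref{Aa},
\[ e = (1-\phi\cdot u)(\bar a - b), \qquad C - \bar A = (\bar a - b)\phi^\T = e\psi^\T. \]
Hence $(y,\tilde L)$ determines $v = e/|e|$ and $P_{v^\perp}\bar A = P_{v^\perp}C$. Together with $v^\T\bar A$ it determines $\psi$, then $\phi$, and finally $B = \tilde A + \tilde a\phi^\T$. So \eqref{row} implies that $h(W \mid y,\tilde L) \le m-q+s'$.

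We have $I(W;y) = 0$ and $I(W,y;\tilde y) = I(W;\tilde y) + I(y;\tilde y \mid W) = 0$. Using \eqref{hA} for the second copy, we conclude that
\[ h(W) = h(W \mid y,\tilde y) \le h(\tilde L \mid \tilde y) + h(W \mid y,\tilde L) \le m(k+1) - q(c+1) + 2s'. \]
By \eqref{sPrime}, this contradicts (R). The proof of Theorem \ref{disc} is complete. \qed

\section{Proof of Theorem \ref{sharp}}\label{s:ex}

The examples are products built from the planar construction of Kaufman and Mattila \cite{KM}. For orthogonal projections, the lower bound is due to \cite{GanBL,C}. Fix a sufficiently rapidly increasing sequence $(n_j)$. For $\alpha \in [0,1]$, let
\[ J(\alpha) := \{x \in [0,1] : \dist(x,n_j^{-\alpha}\Z) \le n_j^{-1} \text{ for all } j\}. \]
Then $\Hd J(\alpha) = \alpha$, see \cite[Example 4.7]{FaBook}. Note that $J(0) = \{0,1\}$ and $J(1) = [0,1]$. The dimension of a product of such sets is the sum of their dimensions: the lower bound is general, and the upper bound follows by covering at the scales $n_j^{-1}$.

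Let $l = \lfloor\sigma\rfloor$, $\gamma = \sigma-l$ and $\alpha = t-\sigma-q+1 \in (0,1]$, so that $s_0 = \max\{\gamma-\alpha,0\}$. Put $\Xi = J(s_0)$ if $s_0 > 0$, and $\Xi = \{0\}$ otherwise. For $\xi \in \Xi$, the set $J(\gamma) - \xi J(\alpha)$ lies within $O(n_j^{-1})$ of $n_j^{-\gamma}\Z$ for every $j$. So it has dimension at most $\gamma$. Define
\[ K := \big([0,1]^{q-1} \times J(\alpha) \times \{0,1\}^{m-q}\big) \times \big([0,1]^l \times J(\gamma) \times \{0,1\}^{c-1}\big) \subset \R^m \times \R^k. \]
Then $\Hd K = t$. For every $t' < t$, the set $K$ supports a $t'$-Frostman product measure none of whose factors is a point mass. Such a measure is not supported on a hyperplane. Hence $U_K = \PP^d$.

Consider the planes \eqref{chart} which satisfy the following two conditions.
\begin{itemize}
\item The first $q$ coordinates of $\phi$ vanish, and $|\phi| \le 1/(2m)$.
\item The block of $B$ formed by the last $c$ rows and the first $q$ columns vanishes, except that the entry $\xi$ in position $(l+1,q)$ ranges over $\Xi$.
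\end{itemize}
These planes form a set of dimension $m(k+1)-q(c+1)+s_0$. Those with $\phi = 0$ form a subset of $\cW_\infty$ of dimension $mk-qc+s_0$.

By \eqref{Aa}, $\pi_W$ is equivalent to $(u,z) \mapsto (z-Bu)/(1-\phi\cdot u)$. Split $K$ into finitely many pieces by fixing the coordinates in $\{0,1\}^{m-q}$ and $\{0,1\}^{c-1}$. On each piece the denominator is constant, and the numerator lies in a translate of $\R^l \times (J(\gamma)-\xi J(\alpha)) \times \{0\}^{c-1}$. So $\Hd\pi_W(K) \le l+\gamma = \sigma$. This proves the sharpness of Theorems \ref{main} and \ref{main3}, and it accounts for the first term of the minimum in Corollary \ref{main2}.

For the second term, let $K$ be any compact $t$-dimensional subset of a $\lceil t\rceil$-plane $U$. Since $\lceil t\rceil \le m+l$, the planes $W$ with $\dim\pi_W(U) \le l$ form a variety of codimension $(\lceil t\rceil-l)c$, as in the proof of Corollary \ref{main2}. All of them are exceptional for $K$. \qed

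\end{document}
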